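\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rem}[equation]{Remark}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\gd}{{\mathfrak d}}
\newcommand{\gM}{{\mathfrak M}}
\newcommand{\gP}{{\mathfrak P}}
\newcommand{\gS}{{\mathfrak S}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\ov}[1]{\overline{#1}}

\begin{document}
\title{Semistable Varieties over $\Q$ Bad Only at $2$}
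\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth proper variety over $\Q$ with good reduction at all odd primes and semistable reduction at $2$. We prove that $h^{i,j}(X)=0$ whenever $i\ne j$ and $i+j\le 3$. Thus the theorem of Fontaine and Abrashkin on smooth proper schemes over $\Z$ remains true when a semistable fiber at $2$ is allowed. In particular, $X$ is neither a K3 surface nor a Calabi--Yau threefold. The proof is unconditional.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Intro}

Fontaine \cite{Fo1,Fo3} and Abrashkin \cite{Ab1} proved that the Hodge numbers of a smooth proper variety over $\Q$ with everywhere good reduction satisfy
\begin{equation}\label{FA}
h^{i,j}=0 \quad\text{for } i\ne j \text{ and } i+j\le 3.
\end{equation}
The case $i+j=1$ is the conjecture of Shafarevich that $\Z$ carries no non-zero abelian scheme. Their proofs play an upper bound for the ramification of torsion \'etale cohomology against lower bounds for discriminants.

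How much of \eqref{FA} survives if one small prime $p$ of semistable reduction is permitted? In degree $1$, Brumer and Kramer \cite{BK1} and Schoof \cite{Sc} showed that the vanishing persists exactly for $p=2,3,5,7,13$. Abrashkin \cite{Ab2} took up the higher degrees and proved that $h^{2,0}=0$ when $p=3$. We know of no earlier result in degree $3$, for any $p$. This paper settles the question for $p=2$.

\begin{Def}\label{level}
A smooth, proper, geometrically connected variety $X$ over $\Q$ is {\em semistable of level $2$} if it has a smooth proper model over $\Z_p$ for each odd prime $p$, and a regular proper flat model over $\Z_2$ whose special fiber is a reduced divisor with normal crossings.
\end{Def}

\begin{theo}\label{MainThm}
If $X$ is semistable of level $2$, then \eqref{FA} holds for $X$. More precisely:
\begin{enumerate}[{\rm i)}]
\item Let $m$ be odd, and suppose that $h^{i,j}(X)=0$ whenever $i+j=m$ and $|i-j|>3$. Then $b_m(X)=0$. In particular, $b_1(X)=b_3(X)=0$.
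\item The Galois module $H^2(X_{\ov\Q},\Q_5)$ is a sum of copies of $\Q_5(-1)$. If $h^{4,0}(X)=0$, then $H^4(X_{\ov\Q},\Q_5)$ is a sum of copies of $\Q_5(-2)$.
\end{enumerate}
\end{theo}

The difficult case is degree $3$. To treat the weights $0,\dots,3$ by Fontaine--Laffaille theory, one would use an auxiliary prime $\ell\ge5$. The best resulting bound for the root discriminant is $5^{7/4}\,2^{4/5}>29$, while Odlyzko's unconditional estimates stop at $4\pi e^{\gamma}=22.38\ldots$ So we work with $2$-adic cohomology, although it is only semistable at $2$ and its weights lie well outside the Fontaine--Laffaille range.

Ramification bounds for semistable representations of arbitrary weight were given by Caruso and Liu \cite{CL}, in odd residue characteristic. Formally putting $p=2$ in their estimate would give $2^{37/8}>24$, which is still too large. We obtain $2^{17/4}<19.03$. We also need a substitute for the splitting of extensions of Fontaine--Laffaille modules. The outcome is the following statement about Galois representations of any dimension.

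\begin{theo}\label{TwoAdic}
Let $V\ne0$ be a $\Q_2$-representation of $G_\Q$, unramified at all odd primes and semistable at $2$, with Hodge--Tate weights in $[0,3]$. Then $G_\Q$ acts on $V$ through a pro-$2$ group. If $V$ is pure of weight $w$ at the prime $7$, then $w$ is even.
\end{theo}

Geometric consequences, and some cases that we leave open, are in \S\ref{Varieties}. No machine computation is used.

\section{Overview}\label{Overview}

Representations are continuous and finite-dimensional. We write $\chi$ for the $\ell$-adic cyclotomic character and give $\chi^{-1}$ the Hodge--Tate weight $1$, so that $H^m$ has weights in $[0,m]$. A representation unramified at $7$ is {\em pure of weight} $w\in\Z$ at $7$ if the eigenvalues of geometric Frobenius at $7$ are algebraic numbers all of whose conjugates have absolute value $7^{w/2}$. The valuation $v$ on $\ov\Q_\ell$ satisfies $v(\ell)=1$. The valuation of a vector or matrix is the least valuation of an entry. Ramification at infinity is always allowed.

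Sections \ref{Kisin} and \ref{Local} are local at $2$. In \S\ref{Kisin}, we write down the Artin--Schreier equation of an extension of two Kisin modules of rank one modulo $2$. In height at most $3$, an extension whose submodule has the larger degree either splits or cuts out the unramified quadratic extension. If the latter is excluded, every Kisin module of non-integral slope has a quotient of larger slope (Proposition \ref{Quotient}). In \S\ref{Local}, we prove the ramification bound.

In \S\ref{Fields}, discriminant estimates show that the $2$-division field of a representation as in Theorem \ref{TwoAdic} is a $2$-extension of $\Q$. All its $2$-power division fields are then totally ramified at $2$, so \S\ref{Kisin} applies. On the other hand, purity forces every quotient of the Kisin module to have slope $w/2$. This proves Theorem \ref{TwoAdic} in \S\ref{Pure}. Even degrees are handled there with $\ell=5$, by the method of \cite{Fo3}.

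Reordering composition factors by means of the vanishing of extension groups is the strategy of Fontaine \cite{Fo1} and Schoof \cite{Sc}. For group schemes at $2$, Brumer and Kramer \cite{BK2} prove such vanishing by comparing local equations of Artin--Schreier type with the available global fields. Lemma \ref{Split} makes a comparison of this kind for Kisin modules.

\subsection*{Discriminants}
Upper ramification groups are numbered as in \cite[IV]{Se}. Let $L/\Q_\ell$ be finite and Galois, with group $D$ and ramification index $e$. If $w_0\ge0$ and $D^w=1$ for all $w>w_0$, then the different satisfies
\begin{equation}\label{different}
v(\gd_{L/\Q_\ell})=\int_{-1}^{\infty}\Bigl(1-\frac1{|D^w|}\Bigr)\,dw\le(1+w_0)\Bigl(1-\frac1e\Bigr).
\end{equation}
For a totally imaginary number field $L$ of degree $n$ and root discriminant $\rd(L)$, Poitou's unconditional form \cite{Po} of Odlyzko's bound gives
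$$
\log\rd(L)\ge 3.1082-6.8605\,n^{-2/3}.
$$
We need the following five instances:
\begin{equation}\label{Poitou}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c||c|c|c|c|c}
\rd(L)\le & 2^{17/4} & 16 & 5^{3/2}\,2^{4/5} & 5^{5/4}\,2^{4/5} & 5\\ \hline
n\le & 274 & 92 & 344 & 45 & 9
\end{array}
\end{equation}
We also use the fact that $\Q(\zeta_5)$ and $\Q(\zeta_{16})$ have class number one.

\section{Some Kisin modules}\label{Kisin}

Fix elements $\pi_s$ of $\ov\Q\subset\ov\Q_2$ with $\pi_0=2$ and $\pi_{s+1}^2=\pi_s$. Let $G=G_{\Q_2}$, and let $G_\infty$ be the subgroup fixing every $\pi_s$. Let $R=\varprojlim\cO_{\ov\Q_2}/2$, the limit being taken under squaring. It contains $u=(\pi_s)_{s\ge0}$, and we normalize its valuation by $v(u)=1$. Its fraction field is denoted $C^\flat$.

Put $\gS=\Z_2[[u]]$, with $\varphi(u)=u^2$, and $E=u-2$. Embed $\gS$ in the Witt ring $W(R)$ by sending $u$ to its Teichm\"uller lift. A {\em Kisin module} will mean a finite free $\gS$-module $\gM$ with a semilinear map $\varphi$ such that $E^3$ kills the cokernel of $\varphi^*\gM\to\gM$. Its Galois module is the $\Z_2[G_\infty]$-lattice
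$$
T(\gM)=(\gM\otimes_\gS W(C^\flat))^{\varphi=1}.
$$
A {\em Kisin module modulo $2$} is defined in the same way over $\F_2[[u]]$, with $u^3$ in place of $E^3$ and $C^\flat$ in place of $W(C^\flat)$. Thus all our modules have height at most $3$.

We recall some facts from \cite{Fo2,Ki}. The group $G_\infty$ is identified with the absolute Galois group of $\F_2((u))$, compatibly with inertia groups. The functor $T$ is exact and preserves ranks and tensor products. For a Kisin module $M$ modulo $2$, the $G_\infty$-submodules of $T(M)$ correspond to the saturated $\varphi$-stable submodules of $M$. These submodules, and the quotients by them, are again Kisin modules modulo $2$. If $\det\varphi$ on $\gM$ is a unit times $E^k$, we put $\deg\gM=k$. Then
\begin{equation}\label{det}
\det T(\gM)=\chi^{-\deg\gM}\cdot(\text{an unramified character of }G_\infty).
\end{equation}

For a finite free $\F_2[[u]]$-module $S$ with semilinear $\varphi$ and $\det\varphi\ne0$, put $\deg S=v(\det\varphi)$. Degree is additive in exact sequences, and $\deg\gM=\deg(\gM/2\gM)$. If $S\subseteq S'$ are $\varphi$-stable of equal rank, then
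\begin{equation}\label{index}
\deg S=\deg S'+\operatorname{length}(S'/S).
\end{equation}
The {\em slope} of a non-zero module is its degree divided by its rank.

\begin{Def}
A Kisin module, or a Kisin module modulo $2$, is {\em totally wild} if the image of $G_\infty$ on its Galois module is a pro-$2$ group and equals the image of inertia.
\end{Def}

This property passes to subquotients of the Galois module and to other lattices in the same $\Q_2[G_\infty]$-module.

\begin{lem}\label{Split}
Let $0\to M'\to M\to M''\to0$ be an exact sequence of Kisin modules modulo $2$, with $M'$ and $M''$ of rank one and of degrees $a$ and $b$, respectively. If $a>b$ and $M$ is totally wild, then the sequence splits.
\end{lem}

\begin{proof}
We have $0\le b<a\le3$. Since $\varphi(h)=h^2$ for $h$ in $\F_2[[u]]$, scaling by units gives a basis $e_1,e_2$ of $M$ with
$$
\varphi(e_1)=u^ae_1,\qquad \varphi(e_2)=xe_1+u^be_2,\qquad x\in\F_2[[u]].
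$$
The height condition gives $v(x)\ge a+b-3$. Put $f_1=u^{-a}e_1$, $f_2=u^{-b}e_2$ and $c=xu^{a-2b}$. Then $\varphi(f_1)=f_1$ and $\varphi(f_2)=f_2+cf_1$. So $T(M)$ is spanned by $f_1$ and $f_2+yf_1$, where
\begin{equation}\label{AS}
y^2+y=c.
\end{equation}

We claim that $v(x)\ge b$. This is clear if $b=0$, and it follows from the height condition if $a=3$. The only other case is $(a,b)=(2,1)$, where $c=x$. If $x$ were a unit, then \eqref{AS} would define the unramified quadratic extension of $\F_2((u))$, and $M$ would not be totally wild. This proves the claim.

Hence $v(c)\ge a-b>0$, and $y=c+c^2+c^4+\cdots$ solves \eqref{AS} in $u^{a-b}\F_2[[u]]$. The vector $e=e_2+yu^{b-a}e_1$ lies in $M$ and satisfies $\varphi(e)=u^be$. It gives the splitting.
\end{proof}

\begin{cor}\label{Line}
A non-zero totally wild Kisin module $M$ modulo $2$ has a $\varphi$-stable submodule of rank one whose degree is at most the slope of $M$.
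\end{cor}

\begin{proof}
A $2$-group acting on an $\F_2$-vector space preserves a full flag. So $M$ has a full flag of saturated $\varphi$-stable submodules. Choose one for which the sequence $(a_1,a_2,\dots)$ of degrees of the graded pieces, read from the bottom, is lexicographically least. If $a_i>a_{i+1}$, then Lemma \ref{Split} allows us to exchange these two pieces, contradicting minimality. Thus $a_1\le a_2\le\cdots$, and $a_1$ is at most the average of the $a_i$.
\end{proof}

To pass to characteristic zero, we use Langton's method of elementary modifications \cite{La}. It was applied to $p$-divisible groups by Fargues \cite{Fa}. See \cite{LW} for Harder--Narasimhan theory in the setting of Kisin modules.

\begin{prop}\label{Quotient}
Let $\gM\ne0$ be a totally wild Kisin module whose slope $\mu$ is not an integer. Then $\gM$ has a non-zero quotient Kisin module of slope greater than $\mu$.
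\end{prop}

\begin{proof}
Put $\nu(S)=\deg S-\mu\rk S$. We construct Kisin modules $\gM=\gM_0\supset\gM_1\supset\cdots$ with $2\gM_i\subseteq\gM_{i+1}$. They all agree after inverting $2$, so each is totally wild of slope $\mu$.

Given $\gM_i$, let $M_i=\gM_i/2\gM_i$. Among the $\varphi$-stable submodules of $M_i$ on which $\nu$ is least, choose $S_i$ of largest rank. By \eqref{index}, every submodule minimizing $\nu$ is saturated. Corollary \ref{Line} gives $\nu(S_i)<0$, because $\mu\notin\Z$. Since $\nu(M_i)=0$, the quotient $Q_i=M_i/S_i$ is non-zero. By the choice of $S_i$,
\begin{equation}\label{positive}
\nu(S)>0\quad\text{for every non-zero $\varphi$-stable submodule $S$ of $Q_i$.}
\end{equation}
Let $\gM_{i+1}$ be the kernel of $\gM_i\to Q_i$. It is free, because $Q_i$ has projective dimension one over $\gS$. As $\varphi^*Q_i\to Q_i$ is injective, the snake lemma embeds the cokernel of $\varphi^*\gM_{i+1}\to\gM_{i+1}$ in that of $\varphi^*\gM_i\to\gM_i$. So $\gM_{i+1}$ is a Kisin module.

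The submodule $2\gM_i/2\gM_{i+1}$ of $M_{i+1}$ gives an exact sequence
$$
0\to Q_i\to M_{i+1}\to S_i\to0.
$$
If $S_i'$ is the image of $S_{i+1}$ in $S_i$, then
$$
\nu(S_{i+1})=\nu(S_{i+1}\cap Q_i)+\nu(S_i')\ge\nu(S_i).
$$
By \eqref{positive}, equality forces $S_{i+1}\cap Q_i=0$. It also forces $S_i'$ to minimize $\nu$, and hence to be saturated. The numbers $\nu(S_i)$ are negative and lie in a discrete subgroup of $\Q$, so they are eventually constant. From then on, the ranks of the $S_i$ do not increase, so they too become constant. After dropping finitely many terms, we may assume that $S_{i+1}\to S_i$ is an isomorphism for all $i\ge0$. We return to the original module at the end.

Surjectivity of $S_{i+1}\to S_i$ says that $\gM_{i+1}=\gM_{i+2}+2\gM_i$. Since $2\gM_{i+1}\subseteq\gM_{i+2}$, induction gives $\gM_i=\gM_{i+1}+2^i\gM_0$. Thus the modules $\gP_i=\gM_0/\gM_i$ satisfy $\gP_i=\gP_{i+1}/2^i\gP_{i+1}$ and $\gP_1=Q_0$.

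All the $Q_i$ have the same rank $h$. Lift a basis of $Q_0$ to $\gM_0$. By Nakayama's lemma, we get compatible surjections $(\gS/2^i)^h\to\gP_i$. The target is a successive extension of $Q_0,\dots,Q_{i-1}$, so both sides have length $ih$ after inverting $u$. The source has no $u$-torsion, so these maps are isomorphisms. Therefore $\gP=\varprojlim\gP_i$ is free of rank $h$, and $\gM_0\to\gP$ is a $\varphi$-equivariant surjection. It follows that $\gP$ is a Kisin module. Since $\gP/2\gP=Q_0$, its slope exceeds $\mu$ by \eqref{positive}.

Finally, let $\mathfrak K$ be the kernel of $\gM\to\gP[1/2]$, and let $\gP'$ be the double dual of the torsion-free module $\gM/\mathfrak K$. It is free over $\gS$, carries an induced $\varphi$, and satisfies $\gP'[1/2]=\gP[1/2]$. At each prime of height one of $\gS$, it agrees with $\gM/\mathfrak K$. Hence $E^3$ times the inverse of the matrix of $\varphi$ on $\gP'$ is integral at all these primes, and so is integral. Thus $\gP'$ is a Kisin module with the same slope as $\gP$, and $\gM\to\gP'$ has finite cokernel. It is a quotient in the sense explained below.
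\end{proof}

Here a {\em quotient Kisin module} of $\gM$ means a Kisin module $\gP$ with a $\varphi$-equivariant map $\gM\to\gP$ that is surjective after inverting $2$. In that case, $T(\gP)[1/2]$ is a quotient of $T(\gM)[1/2]$, which is all that we shall use.

\section{The local division field}\label{Local}

\begin{theo}\label{RamBound}
Let $T$ be a $G$-stable lattice in a semistable $\Q_2$-representation of $G$ with weights in $[0,3]$. Then $G^w$ acts trivially on $T/2T$ for all $w>13/4$.
\end{theo}

Following Caruso and Liu \cite{CL}, we identify points by their truncations in $R$. We control these truncations on a disc, in the spirit of Abbes and Saito \cite{AS}. Prismatic methods were applied to ramification bounds by \v{C}oupek \cite{Co}.

By Kisin \cite{Ki}, there is a Kisin module $\gM$ with $T(\gM)=T|_{G_\infty}$. Fix a basis $e=(e_1,\dots,e_d)$ of $\gM$. The group $G$ acts diagonally on
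$$
T\otimes_{\Z_2}W(C^\flat)=\gM\otimes_\gS W(C^\flat).
$$
Du and Liu \cite{DL} prove, for every prime, that lattices in semistable representations are equivalent to $F$-crystals on the absolute logarithmic prismatic site. They also describe the self-product $\gS'$ of the Breuil--Kisin prism in that site, which they denote $A^{(2)}_{\rm st}$. We use the following consequences, in which $B$ is the matrix of the descent datum of the crystal.
\begin{enumerate}[{\bf P1.}]
\item $\gS'$ is a $(2,E)$-adically complete $\delta$-algebra over $\gS$. It has an element $z$, namely $(u'/u-1)/E$ with $u'$ the second copy of $u$, that generates a dense $\delta$-subalgebra.
\item For each $g$ in $G$, there is a map $f_g\colon\gS'\to W(R)$ of $\delta$-algebras over $\gS$ with $f_g(z)=([g(u)/u]-1)/E$.
\item There is a matrix $B$ in $\GL_d(\gS')$ such that $g(e)=e\,f_g(B)$ for all $g$ in $G$.
\end{enumerate}
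Write $B_g\in\GL_d(R)$ for the reduction of $f_g(B)$ modulo $2$.

\begin{lem}\label{Bg}
If $g$ fixes $\pi_2$, then $B_g\equiv1\pmod{u^4R}$.
\end{lem}

\begin{proof}
Let $\epsilon=(1,-1,\sqrt{-1},\dots)\in R$ be a compatible system of primitive $2$-power roots of unity, so that $v(\epsilon-1)=2$. Put $q=[\epsilon^{1/2}]$. Both $E$ and $1+q$ generate the kernel of Fontaine's map $W(R)\to\cO_{\mathbb C_2}$. By hypothesis, $g(u)/u$ lies in $\epsilon^{4\Z_2}$. So $f_g(z)$ is a multiple of
$$
\eta=\frac{q^8-1}{q+1}=(q-1)(q^2+1)(q^4+1).
$$
Now work in $W(R/u^4R)$. There $q^4=1$, and $2=\mathrm{VF}$ in terms of the Witt vector Verschiebung and Frobenius. Hence
$$
\eta=2(q-1)(q^2+1)=\mathrm V\bigl((q^2-1)(q^4+1)\bigr)=\mathrm V\bigl(2(q^2-1)\bigr)=\mathrm V^2(q^4-1)=0.
$$
The projection $W(R)\to W(R/u^4R)$ is a map of $\delta$-rings, and its target is $(2,E)$-adically separated. Its composites with $f_g$ and $f_1$ agree on $z$, so they agree everywhere by {\bf P1}. Since $f_1(B)=1$, the lemma follows.
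\end{proof}

Write $\varphi(e)=eA$ in $\gM/2\gM$, and choose a matrix $A'$ over $\F_2[[u]]$ with $AA'=u^3$. For a row vector $x$, let $x^{(2)}$ be the vector of squares of its entries. Extend each $\lambda$ in $(T/2T)^\vee$ linearly to $(T/2T)\otimes C^\flat$. Then $\lambda\mapsto\lambda(e)$ identifies $(T/2T)^\vee$ with
$$
\Sigma=\{x\in R^d \mid x^{(2)}=xA\}.
$$
Solutions over $C^\flat$ are automatically integral, since they satisfy $2v(x)\ge v(x)$. From $(g\lambda)(g(e))=g(\lambda(e))$, the Galois action on $\Sigma$ is
\begin{equation}\label{star}
g\star x=g(x)B_g^{-1}.
\end{equation}
For $x$ in $\Sigma$, we have $u^3x=x^{(2)}A'$, and so $3+v(x)\ge2v(x)$. Therefore
\begin{equation}\label{separate}
x\in\Sigma\ \text{ and }\ v(x)>3\quad\Longrightarrow\quad x=0.
\end{equation}

\begin{lem}\label{Disc}
Let $g$ be in $G^w$, with $w>13/4$. Then $g$ fixes $\pi_2$, and $v(g(x)-x)>3$ for every $x$ in $\Sigma$.
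\end{lem}

\begin{proof}
Let $\theta\colon R\to\cO_{\ov\Q_2}/2$ be the projection for which $\theta(u)=\pi_3$. It is $G$-equivariant, has kernel $u^8R$, and divides valuations less than $8$ by $8$. Lift $\theta(x)$ to a vector $y$ over $\cO_{\ov\Q_2}$. Lift $A$ and $A'$ modulo $u^8$ to matrices $A(u)$ and $A'(u)$ over $\Z[u]$. Then
\begin{equation}\label{ycong}
y^{(2)}\equiv yA(\pi_3),\qquad A(\pi_3)A'(\pi_3)\equiv\pi_3^3\pmod 2.
\end{equation}
It is enough to prove that $g(\pi_3)=\pm\pi_3$ and $v(g(y)-y)>3/8$.

Take a finite Galois extension $L/\Q_2$ containing $\pi_3$ and the entries of $y$. Let $I$ be its inertia group and $\cO_0$ the ring of integers of $L^I$. Let $\varpi$ be a uniformizer of $L$, with minimal polynomial $f\in\cO_0[X]$, so that $\cO_L=\cO_0[X]/(f)$. Write $\pi_3=P(\varpi)$ and $y=Y(\varpi)$, with $P\in\cO_0[X]$ and $Y\in\cO_0[X]^d$. Then
\begin{equation}\label{PY}
P^8-2\equiv0\pmod f,\qquad Y^{(2)}\equiv YA(P)\pmod{(2,f)}.
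\end{equation}
The element $g$ fixes $\cO_0$. If it also fixes $\varpi$, we are done. Otherwise, put $t_0=v(g(\varpi)-\varpi)$. For $t\ge t_0$, consider the Gauss valuation on $L[X]$ given by
$$
v_t\Bigl(\sum_jh_j(X-\varpi)^j\Bigr)=\min_j\,\{v(h_j)+jt\}.
$$
It is non-negative on $\cO_L[X]$. For fixed $h\ne0$, the function $v_t(h)$ is continuous and non-decreasing in $t$, and $v(h(g(\varpi)))\ge v_{t_0}(h)$.

Let $\phi$ and $\psi$ be the Herbrand functions of $L/L^I$. Since $g$ is in $G^w$, we have $|I|\,t_0\ge\psi(w)+1$. By \cite[IV, \S3, Lemma 3],
\begin{equation}\label{vf}
v_{t_0}(f)=\sum_{\sigma\in I}\min\{t_0,v(\sigma(\varpi)-\varpi)\}=\phi(|I|\,t_0-1)+1\ge w+1>\tfrac{17}4.
\end{equation}

Put $\rho=v_{t_0}(P-\pi_3)$. The polynomial $P-\pi_3$ vanishes at $\varpi$, so
$$
v_{t_0}(P-\zeta\pi_3)=\min\{\rho,\,v(\pi_3-\zeta\pi_3)\}
$$
for each eighth root of unity $\zeta$. For $\zeta$ of order $2$, $4$ and $8$, the valuation of $\pi_3-\zeta\pi_3$ is $\frac98$, $\frac58$ and $\frac38$, respectively. Factoring $P^8-2$ and using \eqref{PY} and \eqref{vf}, we get
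$$
\rho+\min\{\rho,\tfrac98\}+2\min\{\rho,\tfrac58\}+4\min\{\rho,\tfrac38\}>\tfrac{17}4.
$$
The left side increases with $\rho$ and equals $\frac{17}4$ at $\rho=\frac34$. Hence $\rho>\frac34$. As $g(\pi_3)=P(g(\varpi))$, it follows that $v(g(\pi_3)-\pi_3)>\frac34$, and so $g(\pi_3)=\pm\pi_3$.

Now put $\rho'=\min\{\rho,1\}>\frac34$ and $\Delta=Y-y$. We may assume that $\Delta\ne0$. Squaring is additive modulo $2$, so \eqref{ycong}, \eqref{PY} and \eqref{vf} give
$$
v_t\bigl(\Delta^{(2)}-\Delta A(\pi_3)\bigr)\ge\rho'\quad\text{for all }t\ge t_0.
$$
Multiplying on the right by $A'(\pi_3)$, we find that $\frac38+v_t(\Delta)\ge\min\{2v_t(\Delta),\rho'\}$. Thus $v_t(\Delta)$ never lies in the non-empty open interval $(\frac38,\,\rho'-\frac38)$. But $v_t(\Delta)$ is continuous in $t$, and it tends to infinity with $t$ because $\Delta(\varpi)=0$. Therefore $v_{t_0}(\Delta)\ge\rho'-\frac38>\frac38$. Since $g(y)-y=\Delta(g(\varpi))$, the proof is complete.
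\end{proof}

\begin{proof}[Proof of Theorem \ref{RamBound}]
Let $g$ be in $G^w$ and $x$ in $\Sigma$. Lemmas \ref{Disc} and \ref{Bg}, with \eqref{star}, give $v(g\star x-x)>3$. This difference belongs to $\Sigma$, so it vanishes by \eqref{separate}.
\end{proof}

\section{Arithmetic of the division fields}\label{Fields}

The first result is close to Harbater's study \cite{Ha} of fields of small degree ramified only at $2$. The ramification bound permits a short direct proof.

\begin{prop}\label{TwoField}
Let $L/\Q$ be a finite Galois extension, unramified at all odd primes, on which $G^w$ acts trivially for all $w>13/4$. Then $[L:\Q]$ is a power of $2$.
\end{prop}

\begin{proof}
The Galois field $\Q(\zeta_{16},\pi_2)$ has degree $16$. It satisfies the hypothesis, by the first assertion of Lemma \ref{Disc} and because the last upper break of $\Q_2(\zeta_{2^s})$ is $s-1$ for $s\ge2$. So we may assume that $L$ contains it. The same description of the breaks, with the Kronecker--Weber theorem, shows that $\Q(\zeta_{16})$ is the maximal abelian subfield of $L$. By \eqref{different}, $\rd(L)<2^{17/4}$, and so $[L:\Q]\le274$ by \eqref{Poitou}.

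Let $F$ be the maximal Galois $2$-extension of $\Q$ in $L$, and put $Q=\Gal(F/\Q)$. The Frattini quotient of $Q$ is $\Gal(\Q(\zeta_8)/\Q)$, onto which inertia at $2$ surjects. Hence $2$ is totally ramified in $F$. For any subfield of $F$, the local units above $2$ therefore form a pro-$2$ group. So its abelian extensions of odd degree inside $L$ are everywhere unramified.

Suppose that $N=\Gal(L/F)$ is non-trivial. Its order is at most $17$, so it is solvable. By maximality of $F$, it has no quotient of order $2$. Thus $N^{\rm ab}$ has a simple $Q$-module quotient $W$ of odd order. Let $L'/F$ be the corresponding extension, so that $\Gal(L'/\Q)=W\rtimes Q$. The order of $W$ is either prime or $9$.

If $|W|$ is prime, the commutator subgroup $Q'$ acts trivially on $W$. Then $\Gal(L'/\Q(\zeta_{16}))=W\times Q'$. This gives $\Q(\zeta_{16})$ a non-trivial unramified abelian extension, which is impossible.

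If $|W|=9$, then $9\,[F:\Q]\le274$ forces $[F:\Q]=16$. So $L'$ has degree $144$ and ramification index $16$ at $2$. By \eqref{different}, $\rd(L')\le2^{255/64}<16$, contrary to \eqref{Poitou}.
\end{proof}

\begin{prop}\label{FiveField}
Let $L/\Q$ be a finite Galois extension unramified outside $\{2,5\}$. Assume that its ramification index at $2$ divides $5$, and that $G_{\Q_5}^w$ acts trivially on $L$ for all $w>1/2$. Then $L(\zeta_5)/\Q(\zeta_5)$ is a $5$-extension.
\end{prop}

\begin{proof}
The field $F=\Q(\zeta_5,\sqrt[5]2)$ has degree $20$, ramification index $5$ at $2$, and last upper break $1/4$ at $5$. Tame inertia groups are cyclic, so we may assume that $L$ contains $F$. By \eqref{different}, $\rd(L)<5^{3/2}\,2^{4/5}$. Thus $m=[L:F]\le17$ by \eqref{Poitou}.

We claim that $J=\Gal(L/\Q(\zeta_5))$, of order $5m$, has a normal Sylow $5$-subgroup. If $5\mid m$, then $|J|$ is $25$, $50$ or $75$, and the claim follows from Sylow's theorem. If $5\nmid m$, then wild inertia at $5$ injects into $\Gal(F/\Q)$, so the last upper break of $L$ at $5$ is $1/4$. In that case $\rd(L)<5^{5/4}\,2^{4/5}$ and $[L:\Q]\le45$. Hence $|J|\le10$, and the claim again holds.

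The fixed field $L_0$ of this Sylow subgroup is unramified at $2$ and tame at $5$. So $\rd(L_0)<5$, and $[L_0:\Q(\zeta_5)]\le2$ by \eqref{Poitou}. The ray class group of $\Q(\zeta_5)$ modulo $1-\zeta_5$ is trivial, since the class number is one and the unit $1+\zeta_5$ generates $\F_5^\times$. Therefore $L_0=\Q(\zeta_5)$.
\end{proof}

\section{Pure representations}\label{Pure}

\subsection*{Odd weight}
Let $\Omega$ be the maximal pro-$2$ extension of $\Q$ unramified at all odd primes. It contains every $\pi_s$ and all $2$-power roots of unity. Let $H$ be the subgroup of $\Gal(\Omega/\Q)$ fixing every $\pi_s$. A quotient of a Kisin module yields only a representation of $G_\infty$. The next lemma allows us to apply purity to it.

\begin{lem}\label{Hgroup}
Both $G_\infty$ and its inertia subgroup have image $H$ in $\Gal(\Omega/\Q)$. Moreover, $H$ contains a geometric Frobenius element at $7$.
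\end{lem}

\begin{proof}
The inertia subgroup of $G$ surjects onto the Frattini quotient $\Gal(\Q(\zeta_8)/\Q)$, and hence onto $\Gal(\Omega/\Q)$. The inverse image of $H$ in $G$ is $G_\infty$. This gives the first assertion.

In $\Z_7^\times$, the number $2$ lies in $\mu_3\times(1+7\Z_7)$, on which squaring is bijective. So it has a compatible system of $2$-power roots in $\Q_7$. The polynomials $X^{2^s}-2$ are irreducible over $\Q$, so $\Q(\pi_1,\pi_2,\dots)$ embeds in $\Q_7$. Extend this to an embedding of $\Omega$ in $\ov\Q_7$. The resulting decomposition group lies in $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TwoAdic}]
Let $T$ be a $G_\Q$-stable lattice in $V$. By Theorem \ref{RamBound} and Proposition \ref{TwoField}, the image of $G_\Q$ on $T/2T$ is a $2$-group. So its image on $T$ is a pro-$2$ group, and the action factors through $\Gal(\Omega/\Q)$. By Lemma \ref{Hgroup}, the Kisin module $\gM$ of $T$ is totally wild.

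Suppose that $V$ is pure of weight $w$ at $7$. Let $\gP$ be a quotient Kisin module of $\gM$, of rank $h>0$. Then $V'=T(\gP)[1/2]$ is a quotient of $V$ as a $G_\infty$-module, and so as an $H$-module. By \eqref{det}, the character $\chi^{\deg\gP}\det V'$ of $H$ is trivial on the inertia subgroup of $G_\infty$. It is therefore trivial, by Lemma \ref{Hgroup}. Evaluate it on a geometric Frobenius at $7$ lying in $H$, and take absolute values. This gives $7^{\deg\gP}=7^{wh/2}$.

Thus $\gM$ and all its non-zero quotient Kisin modules have slope $w/2$. By Proposition \ref{Quotient}, $w/2$ is an integer.
\end{proof}

\subsection*{Weight two}
We use the following facts from \cite{FL} and \cite{Fo3}. Torsion Fontaine--Laffaille modules over $\Z_5$ with filtration jumps in $[0,2]$ form an abelian category. It embeds, by an exact and fully faithful covariant functor, in the category of finite $\Z_5[G_{\Q_5}]$-modules. The image is closed under subquotients. It contains $T/5^nT$ for every lattice $T$ in a crystalline representation with weights in $[0,2]$, and these weights are the filtration jumps attached to $T/5T$. The character $U_i=\F_5(-i)$, for $0\le i\le 3$, is in the image exactly when $i\le2$, and its jump is then $i$. Finally, $G_{\Q_5}^w$ acts trivially, for $w>1/2$, on every object of the image that is killed by $5$.

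\begin{prop}\label{FiveAdic}
Let $V$ be a $\Q_5$-representation of $G_\Q$ such that:
\begin{enumerate}[{\rm i)}]
\item $V$ is unramified outside $\{2,5\}$ and crystalline at $5$, with weights in $[0,2]$;
\item $(\sigma-1)^5=0$ on $V$ for every $\sigma$ in an inertia group at $2$;
\item $V$ is pure of weight $2$ at $7$.
\end{enumerate}
Then $V$ is a sum of copies of $\Q_5(-1)$.
\end{prop}

\begin{proof}
Let $T$ be a stable lattice. By (ii), inertia at $2$ acts on $T/5T$ through a group of exponent dividing $5$. This group is tame, hence cyclic. Proposition \ref{FiveField} now shows that $G_{\Q(\zeta_5)}$ acts trivially on each composition factor of $T/5T$. So these factors are among $U_0$, $U_1$ and $U_2$.

We claim that a subquotient $U$ of $T/5^nT$ with
$$
0\to U_i\to U\to U_j\to0,\qquad i>j,
$$
is split. Multiplication by $5$ induces a map $U_j\to U_i$, which must vanish, so $5U=0$. In the Fontaine--Laffaille module of $U$, let $e$ span $\Fil^i$, with $\varphi_i(e)=e$. Complete it to a basis by an element $f$ with $\varphi_j(f)=f+ae$. Since $\varphi_j(e)=5^{i-j}e=0$, the vector $f+ae$ is fixed by $\varphi_j$. Thus $U$ splits over $\Q_5$.

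Over $\Q(\zeta_5)$, the class of $U$ is a Galois-equivariant homomorphism with values in $\F_5(j-i)$, and it is trivial at $5$. On inertia at $2$, it factors through the tame quotient $\F_5(1)$. Arithmetic Frobenius at $2$ acts on this quotient by $2$, while $2^{j-i}$ is $3$ or $4$ in $\F_5$. So the homomorphism is unramified everywhere, and hence zero. As $[\Q(\zeta_5):\Q]$ is prime to $5$, the claim follows.

By repeated exchanges, $T/5^nT$ therefore has a composition series in which the indices of the factors $U_i$ are non-decreasing from the bottom. Let $S_{n,i}$ be the term containing exactly the factors of index at most $i$. Reduction modulo $5^n$ carries $S_{n+1,i}$ onto $S_{n,i}$. Passing to the limit and inverting $5$ gives subrepresentations
$$
0=V_{-1}\subseteq V_0\subseteq V_1\subseteq V_2=V
$$
such that all residual composition factors of $W_i=V_i/V_{i-1}$ are isomorphic to $U_i$. Hence all the weights of $W_i$ equal $i$.

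It follows that $W_i(i)$ is unramified at $5$. Its determinant is also unramified at $2$, by (ii), and so is trivial. Purity forces $W_0=W_2=0$. Then $G_\Q$ acts on $V(1)$ through a pro-$5$ group unramified outside $2$. This group is trivial, because $\Q$ has no cyclic quintic extension unramified outside $2$.
\end{proof}

\section{Semistable varieties of level $2$}\label{Varieties}

\begin{proof}[Proof of Theorem \ref{MainThm}]
By smooth and proper base change, $H^m(X_{\ov\Q},\Q_\ell)$ is unramified outside $\{2,\ell\}$. For $\ell=2$ and $\ell=5$, it is pure of weight $m$ at $7$ by Deligne \cite{De}. By Tsuji's comparison theorem \cite{Ts}, it is semistable at $2$ when $\ell=2$, and crystalline at $5$ when $\ell=5$. In both cases, the weight $i$ has multiplicity $h^{i,m-i}(X)$. For $\ell=5$, each element $\sigma$ of inertia at $2$ satisfies $(\sigma-1)^{m+1}=0$, by Rapoport and Zink \cite{RZ}.

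For (i), write $m=2k+3$ with $k\ge-1$. Then $H^m(X_{\ov\Q},\Q_2)(k)$ has weights in $[0,3]$ and is pure of weight $3$ at $7$. It vanishes by Theorem \ref{TwoAdic}.

For (ii), apply Proposition \ref{FiveAdic} to $H^2(X_{\ov\Q},\Q_5)$ and, when $h^{4,0}(X)=0$, to $H^4(X_{\ov\Q},\Q_5)(1)$. In particular $h^{2,0}(X)=0$, which together with (i) gives \eqref{FA}.
\end{proof}

\begin{cor}\label{LowDim}
Let $X$ be semistable of level $2$. Assume that $\dim X\le3$, or more generally that $\dim X\le5$ and $h^{4,0}(X)=h^{5,0}(X)=0$. Then $h^{i,j}(X)=0$ for all $i\ne j$. For every odd prime power $q$, a good reduction of $X$ has exactly $\sum_kb_{2k}(X)\,q^k$ points over $\F_q$.
\end{cor}

\begin{proof}
Theorem \ref{MainThm} covers all degrees up to $5$, and Poincar\'e duality gives the rest. So the odd cohomology vanishes and $H^{2k}(X_{\ov\Q},\Q_5)$ is a sum of copies of $\Q_5(-k)$. The assertions follow from the comparison theorem and the trace formula.
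\end{proof}

For example, no K3 surface and no Calabi--Yau threefold is semistable of level $2$. The corollary applies to every Fano variety of dimension at most $5$, so it also excludes cubic fourfolds. Theorem \ref{MainThm}(i) excludes smooth cubic hypersurfaces of every odd dimension up to $11$, since their middle cohomology is non-zero and has $|i-j|\le3$.

\begin{Rem}
The newform of weight $4$ on $\Gamma_0(5)$ gives representations that are pure of weight $3$ and semistable, with $5$ as their only bad prime. So an argument using only Galois representations can give $b_3=0$ at most for the bad primes $2$ and $3$, there being such a newform of every prime level $p\ge5$. We do not settle degree $3$ for the prime $3$. Similarly, the newform of weight $8$ on $\Gamma_0(2)$ shows that the interval $[0,3]$ in Theorem \ref{TwoAdic} cannot be replaced by $[0,7]$. We do not treat the intermediate intervals, and we do not prove that $h^{4,0}$ vanishes in level $2$.
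\end{Rem}

\end{document}
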